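\documentclass[11pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\mathit{rank}}
\newcommand{\hrank}{\mathit{hrank}}
\newcommand{\mon}{\mathit{mon}}
\newcommand{\ud}{\mathit{ud}}
\newcommand{\Mon}{\mathcal{M}}
\newcommand{\Exp}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newenvironment{proof}
{\noindent {\bf Proof }}
{{\hfill $\Box$}\par\medskip}

\begin{document}

\title{The Log-Rank Conjecture for Hereditary Communication Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a communication problem \emph{hereditary} if Bob's inputs form a family of
sets that is closed under taking subsets, and Alice's inputs are Boolean functions
on that family, from a class that is closed under setting variables to~0.
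Examples are the clique versus independent set problem, all AND-functions
$g(x\wedge y)$, and all functions $g(x\wedge y)$ on two arbitrary down-closed domains.
We prove the log-rank conjecture for every hereditary problem, with no dependence
on the input length. Exact quantum protocols, even with unlimited entanglement,
therefore have at most a polynomial advantage on this class.
It also follows that the deterministic complexity of \emph{every} Boolean matrix is
polynomially related to the logarithm of the least rank of a hereditary matrix
containing it.
When Bob can receive any $n$-bit string we prove more: a hereditary problem is
either easy for deterministic protocols or contains a large instance of unique
disjointness. Finally, we answer a question of Buhrman and de~Wolf negatively: the
approximate rank of an AND-function can be far below the number of monomials needed
to approximate~$g$.
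\end{abstract}

\section{Introduction and Statement of Results}

Alice holds $x\in X$, Bob holds $y\in Y$, and they want to learn the value of a total
Boolean function $f(x,y)$ while talking as little as possible. Let $D(f)$ be the number
of bits this takes deterministically. Let $Q^*(f)$ be the number of qubits it takes if
they share unlimited entanglement and must always be right.
Buhrman and de~Wolf~\cite{bw} proved that
\begin{equation}\label{eqbw}
\frac{\log\rank(f)}{2}\leq Q^*(f)\leq D(f),
\end{equation}
where $\rank(f)$ is the real rank of the communication matrix.
Their first open question was whether $Q^*(f)$ and $D(f)$ are always polynomially
related. For bounded-error protocols the corresponding statement is false, by a
recent result of Gavinsky~\cite{gavinsky}. For exact protocols it would follow from the
log-rank conjecture of Lov\'asz and Saks~\cite{ls}, which says that $D(f)$ is at most a
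polynomial in $\log\rank(f)$.

In general the conjecture is wide open. Sudakov and Tomon~\cite{st} proved
$D(f)\in O(\sqrt{\rank(f)})$, and the largest known gap between $D(f)$ and
$\log\rank(f)$ is quadratic~\cite{gpw,pabbaraju}. Polylogarithmic upper bounds
come mainly from two methods. The first starts from a small cover of the 1-inputs by
rectangles. It was found by Yannakakis~\cite{yannakakis} for the clique versus
independent set problem and extended in~\cite{ls}. The second applies to
\emph{AND-functions} $f(x,y)=g(x\wedge y)$ with $g:\bits^n\to\bits$. Their rank is the
number of monomials of $g$~\cite{bw}, and Knop, Lovett, McGuire and Yuan~\cite{klmy}
proved $D(f)\in O(\log^5\rank(f)\cdot\log n)$ by finding a variable that occurs in many
monomials.

We prove the conjecture for a class that contains both kinds of problems, and in which
neither a small cover nor a popular variable is given. We do not settle the
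conjecture, or the question of Buhrman and de~Wolf, for all matrices.

\subsection{Exact protocols}

We identify $n$-bit strings with subsets of $[n]=\{1,\ldots,n\}$. A family of sets is
\emph{down-closed} if it contains all subsets of its members.
We call $f:X\times Y\to\bits$ \emph{hereditary} if
\begin{enumerate}
\item $Y\subseteq\bits^n$ is down-closed, and
\item for all $x\in X$ and $w\in Y$ there is an $x'\in X$ with
$f(x',y)=f(x,y\cap w)$ for all $y\in Y$.
\end{enumerate}
Here are three sources of such problems.
First, every AND-function is hereditary. Up to repeated rows and columns, this includes
every function of the meet of two elements of a finite lattice, which is the setting
of~\cite{ls}.
Second, let $X$ and $Y$ be any two down-closed families, such as the independent sets of
two hypergraphs or matroids. Then $g(x\cap y)$ is hereditary for every Boolean function
$g$ on $X\cap Y$. Clique versus independent set is the case $g(z)=|z|$. Note that the
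polynomial for $g$ need not be Boolean, or even small, outside $X\cap Y$.
Third, Alice may hold a function from any class that is closed under setting variables
to~0, and Bob a point at which it is to be evaluated.

\begin{theorem}\label{thmain}
If $f$ is hereditary and has rank $r\geq 2$, then $D(f)\in O(\log^{17}r)$.
\end{theorem}

The bound does not depend on $n$, and we have not tried to optimize the exponent.
By~(\ref{eqbw}), deterministic and exact quantum communication, with or without
entanglement, are polynomially related for hereditary problems.

The class is as rich as the conjecture allows it to be. Define the \emph{hereditary rank}
$\hrank(f)$ of an arbitrary $f$ as the least rank of a hereditary matrix that contains the
matrix of $f$, up to repeated rows and columns. We show that $D(f)$ and $\log\hrank(f)$
are polynomially related for all $f$. So the full log-rank conjecture is equivalent to
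the statement that every Boolean matrix can be extended to a hereditary one with a
quasipolynomial increase in rank.

The proof of Theorem~\ref{thmain} studies random unions of monomials. We restrict Bob's
inputs until no few further restrictions can remove a noticeable fraction of the
monomials of Alice's function. At that point a union of random monomials is likely to be
a legal input for Bob, and is unlikely to contain any other piece of a monomial
by accident. A switching lemma then yields a total Boolean function whose
sensitivity is too large for its degree. So no nonconstant monomials can be left.

\subsection{Bounded-error protocols}

Razborov~\cite{razborov03} determined, up to a logarithmic factor, the bounded-error
quantum complexity $Q_2^*(f)$ of AND-functions with symmetric $g$. Recently Bhattacharya,
Byramji, Chattopadhyay, Dahiya and Lovett~\cite{bbcdl}, building on~\cite{cdl}, treated all
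AND-functions. Through a lower bound on the approximate $\gamma_2$-norm they proved
$D(f)\in O(Q_2^*(f)^7\log^2n)$ and $D(f)\in O(R_2^{pub}(f)^5\log^2n)$, where
$R_2^{pub}$ is public-coin randomized complexity.

We show that a single obstruction is behind such equivalences. Let $\ud(f)$ be the
largest $m$ such that $f$ or its negation contains unique disjointness on $m$ elements.

\begin{theorem}\label{thud}
Let $f$ be hereditary with $Y=\bits^n$, and let $u=\max(\ud(f),2)$. Then
$$
\log\rank(f)\in O(u^2\log^4u\cdot\log(n+1)).
$$
\end{theorem}

The exponent 2 is optimal. Together with Theorem~\ref{thmain} this gives a dichotomy:
up to polynomials and factors of $\log n$, such an $f$ is exactly as hard as the largest
instance of unique disjointness inside it. For AND-functions it lowers the randomized
exponent of~\cite{bbcdl} from 5 to $4+o(1)$. It does not improve their quantum exponent.

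Finally, Buhrman and de~Wolf asked whether the identity $\rank(f)=\mon(g)$ for
AND-functions has an approximate version $\widetilde{\rank}(f)\approx\widetilde{\mon}(g)$.
It does not.

\begin{theorem}\label{thmon}
For every even $k\geq 2$ and every $N\geq 16$ there is a Boolean function $g$ on $n=kN$
variables such that $f(x,y)=g(x\wedge y)$ satisfies
$$
\log\widetilde{\rank}(f)\leq 2Q_2(f)\in O(\sqrt k+\log\log N),
\qquad\mbox{while}\qquad
\widetilde{\mon}(g)\geq\frac{(N/4)^{k/2}}{2n}.
$$
\end{theorem}

In short, the results are these.
\begin{itemize}
\item For every hereditary $f$, the quantities $\log\rank(f)$, $Q^*(f)$ and $D(f)$ are
polynomially related.
\item If Bob's domain is the whole cube, then $\ud(f)$, $Q_2^*(f)$ and $R_2^{pub}(f)$ join
this list, up to powers of $\log n$.
\item An AND-function can have approximate rank $2^{O(\sqrt n)}$ although approximating
$g$ takes $2^{\Omega(n)}$ monomials.
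\end{itemize}

\section{Preliminaries}

All sets are finite and logarithms are binary. We refer to~\cite{kn} for classical and
to~\cite{bw} for quantum protocols. The subscript 2 indicates error at most $1/3$, and a
star indicates prior entanglement. The \emph{approximate rank} $\widetilde{\rank}(f)$ is
the least rank of a real matrix within $1/3$ of the matrix of $f$ in every entry.
Similarly, $\widetilde{\mon}(g)$ is the least number of monomials in a polynomial that is
within $1/3$ of $g$ on $\bits^n$. It is shown in~\cite{bw} that
$\log\widetilde{\rank}(f)\leq 2Q_2(f)$.

By M\"obius inversion, a real function $p$ on a down-closed family $\Delta$ has a unique
expansion
$$
p(w)=\sum_{T\subseteq w}c_T\qquad(w\in\Delta).
$$
The sets $T\in\Delta$ with $c_T\neq 0$ are the \emph{monomials} of $p$.
A \emph{block} of $p$ is a nonempty monomial that contains no other nonempty monomial.
If $B$ is a block, then $p(B)=p(\emptyset)+c_B\neq p(\emptyset)$.

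For $f:X\times Y\to\bits$ with $Y$ down-closed, we write $f_x$ for the row
$y\mapsto f(x,y)$ and $a_S(x)$ for its coefficients. We let $\Mon(f)$ be the family of all
sets that are a monomial of at least one row. The next lemma extends the identity
$\rank(f)=\mon(g)$ of~\cite{bw}.

\begin{lemma}\label{lemrank}
If $Y$ is down-closed then $\rank(f)\leq|\Mon(f)|$. If $f$ is hereditary then equality holds.
\end{lemma}

\begin{proof}
The functions $y\mapsto[S\subseteq y]$ with $S\in Y$ are linearly independent on $Y$, and
those with $S\in\Mon(f)$ span all rows. Conversely,
$$
\sum_{w\subseteq S}(-1)^{|S\setminus w|}f_x(y\cap w)=a_S(x)\,[S\subseteq y].
$$
If $f$ is hereditary, the left-hand side is a linear combination of rows.
\end{proof}

We use two known results on total Boolean functions $h:\bits^k\to\bits$. Let $s(h)$ be the
\emph{sensitivity} of $h$, the largest number of coordinates at one input whose individual
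flips change the value. Nisan and Szegedy~\cite{ns} and Huang~\cite{huang} proved,
respectively,
\begin{equation}\label{eqsens}
s(h)\leq 2\deg(h)^2\qquad\mbox{and}\qquad s(h)\geq\sqrt{\deg(h)}.
\end{equation}
We also use the following form of a result of Nisan and Wigderson~\cite{nw}.
Its proof is recalled in Appendix~\ref{appnw}.

\begin{lemma}[Nisan and Wigderson]\label{lemnw}
Let $\rank(f)\leq r$ with $r\geq 2$. Suppose every nonempty submatrix has a monochromatic
rectangle containing at least a $2^{-c}$ fraction of its entries.
Then $D(f)\in O((c+\log r)\log r)$.
\end{lemma}

\section{Random Unions of Blocks}\label{secblocks}

Fix an integer $r\geq 2$. In this section and the next we use the parameters
$$
d=\lceil\log r\rceil+2,\qquad k=2d^2,\qquad\eps=\frac{1}{8k},\qquad t=16k^3.
$$
A \emph{residual of order $i$} of a function $p$ is a set of the form
$T_0\setminus(T_1\cup\cdots\cup T_i)$, where $T_0,\ldots,T_i$ are nonempty monomials of $p$.
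Order 0 is allowed.

The following lemma is the step that forces Boolean values to matter. Viewing minimal
monomials as sensitive blocks and then applying~(\ref{eqsens}) is an idea from~\cite{klmy}.
The first case of the proof is a spreadness argument of the kind used for
sunflowers~\cite{alwz}, and the second is modelled on H\aa stad's switching
lemma~\cite{hastad}.

\begin{lemma}\label{lemcore}
Let $\Delta$ be down-closed and let $p:\Delta\to\bits$ be nonconstant with at most $r$
nonempty monomials. Let $B_1,B_2,\ldots$ be independent samples from any distribution on the
blocks of $p$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some nonempty residual $R$ of order at most $k$ has
$\Pr[R\subseteq B_1\cup\cdots\cup B_t]\geq 1/2$.
\item[(b)] $\Pr[B_1\cup\cdots\cup B_k\in\Delta]\leq 1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence of sets is an \emph{irredundant cover} of $R$ if its union contains $R$ and the
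union of no proper subsequence does. Let $\theta(R,\ell)$ be the probability that
$B_1,\ldots,B_\ell$ is an irredundant cover of $R$. Thus $\theta(R,0)$ is 1 if $R$ is empty
and 0 otherwise. Call $(R,\ell)$ \emph{admissible} if $R$ is a residual of some order $i$
with $i+\ell\leq k$.

\medskip
{\bf Case 1: $\theta(R,\ell)>\eps^\ell$ for some admissible pair.}
Take an admissible pair that maximizes $\theta(R,\ell)/\eps^\ell$, and write
$\theta=\theta(R,\ell)$. Then $\ell\geq 1$ and $R\neq\emptyset$.

Suppose that $j$ of the $\ell$ blocks have been fixed, where $0\leq j\leq\ell$, and let $R'$
be $R$ minus their union. For all $\ell$ blocks to form an irredundant cover of $R$, the other
$\ell-j$ must form an irredundant cover of $R'$. The pair $(R',\ell-j)$ is admissible, so by
maximality this has probability
\begin{equation}\label{eqspread}
\theta(R',\ell-j)\leq\theta\eps^{-j}.
\end{equation}

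Fill an array of $\ell$ rows and $q=16k^2$ columns with independent blocks. This uses at
most $t$ blocks. A \emph{transversal} picks one entry from each row. Let $W$ count the
transversals that are irredundant covers of $R$, so that $\Exp W=q^\ell\theta$.
At most $\binom{\ell}{j}q^{\ell-j}$ transversals share exactly $j$ positions with a given one.
By~(\ref{eqspread}),
$$
\Exp W^2\leq q^\ell\theta\sum_{j=0}^{\ell}\binom{\ell}{j}q^{\ell-j}\theta\eps^{-j}
=(\Exp W)^2\left(1+\frac{1}{2k}\right)^{\ell}\leq 2(\Exp W)^2.
$$
By Cauchy--Schwarz, $\Pr[W>0]\geq(\Exp W)^2/\Exp W^2\geq 1/2$. This gives (a).

\medskip
{\bf Case 2: $\theta(R,\ell)\leq\eps^\ell$ for all admissible pairs.}
Sample $B_1,\ldots,B_k$. For $b\in\bits^k$ let $U(b)=\bigcup_{j:b_j=1}B_j$, and for each
nonempty monomial $T$ let $C_T(b)=[T\subseteq U(b)]$. The following decision tree
computes $C_T$.
\begin{quote}
Let $R$ be $T$ minus the blocks $B_j$ for which $b_j=1$ has been seen so far.
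If $R$ is empty, output 1. If the blocks with unqueried indices do not cover $R$, output 0.
Otherwise choose a set $J$ of unqueried indices whose blocks form an irredundant cover
of $R$, query $b_j$ for all $j\in J$, and repeat.
\end{quote}
Suppose the tree has a path with $\ell\geq d$ queries. Record the successive sets
$J_1,J_2,\ldots$ on this path, together with the answers. The sets are nonempty and disjoint,
so $\ell\leq k$. There are at most $(4k)^\ell$ possible records with $\ell$ queries:
we list the indices, mark where each set ends, and give the answers.

Fix one record. For it to occur, the blocks indexed by each $J_i$ must form an irredundant
cover of a residual $R_i$. This residual is determined by the recorded answers and by the
blocks indexed by $J_1,\ldots,J_{i-1}$. The pair $(R_i,|J_i|)$ is admissible, and the blocks
indexed by $J_i$ are independent of the earlier ones. So the record occurs with probability
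at most $\prod_i\eps^{|J_i|}=\eps^\ell$. Hence the tree for $C_T$ has depth at least $d$ with
probability at most
$$
\sum_{\ell\geq d}(4k\eps)^\ell=2^{1-d}\leq\frac{1}{2r}.
$$
With probability at least $1/2$, therefore, all the trees have depth less than $d$, and so all
the $C_T$ have degree less than $d$.

Whenever this happens we must have $B_1\cup\cdots\cup B_k\notin\Delta$. Otherwise every $U(b)$
lies in $\Delta$, and
$$
h(b)=p(U(b))=c_\emptyset+\sum_{T\neq\emptyset}c_TC_T(b)
$$
is a total Boolean function of degree less than $d$. Since $p(B_j)\neq p(\emptyset)$ for all
$j$, its sensitivity at the all-0 input is $k=2d^2$, which contradicts~(\ref{eqsens}).
This gives (b).
\end{proof}

\section{Log-Rank Upper Bound}\label{secupper}

We prove the following statement, which needs no closure property on Alice's side.
By Lemma~\ref{lemrank} it implies Theorem~\ref{thmain}.

\begin{theorem}\label{thsparse}
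Let $Y$ be down-closed and let $f:X\times Y\to\bits$ satisfy $|\Mon(f)|\leq r$, where $r\geq 2$.
Then $D(f)\in O(\log^{17}r)$.
\end{theorem}

Fix a nonempty submatrix $X_0\times Y_0$. The set $Y_0$ need not be down-closed.
We will find a large monochromatic rectangle in this submatrix.

\subsection{A tree of column sets}

A \emph{test} is a set $S_0\setminus(S_1\cup\cdots\cup S_i)$ with $0\leq i\leq k$ and
$S_0,\ldots,S_i\in\Mon(f)$. There are at most $L=r^{k+2}$ tests. A test $R$ splits any
$Z\subseteq Y$ into a \emph{yes-part} $\{y\in Z\mid R\subseteq y\}$ and a \emph{no-part},
which is the rest.

We \emph{prune} a nonempty $Z$ as follows. As long as some part of the current set, under some
test, is nonempty and has fewer than $|Z|/(4L)$ elements, we delete that part. Here $|Z|$ is
the size before pruning, and ties are broken by a fixed rule. Each of the at most $2L$ parts is
deleted at most once, so more than half of $Z$ survives. Every nonempty part of the pruned set
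has at least $|Z|/(4L)$ elements.

Now build a tree whose nodes are labelled by nonempty subsets of $Y_0$. The root is $Y_0$,
pruned. A node has one child for each of its nonempty parts, namely that part, pruned.
By construction:
\begin{equation}\label{eqtree}
\mbox{there are at most $(2L)^j$ nodes at depth $j$, each of size at least $|Y_0|/(2(8L)^{j})$.}
\end{equation}
The tree does not depend on Alice's input. We show next that every row is constant on some
node of small depth.

\subsection{Removing monomials}

Fix a row $x$. For nonempty $Z\subseteq Y$ define
$$
K_Z=\bigcap_{y\in Z}y,\qquad
\Delta_Z=\{w\mid w\subseteq y\setminus K_Z\mbox{ for some }y\in Z\},\qquad
p_Z(w)=f_x(K_Z\cup w).
$$
The family $\Delta_Z$ is down-closed. Since $Y$ is down-closed, $p_Z$ is a well-defined Boolean
function on $\Delta_Z$. The coefficient of $T$ in $p_Z$ is the sum of the $a_S(x)$ with
$S\setminus K_Z=T$. So every monomial of $p_Z$ has the form $S\setminus K_Z$ with
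$S\in\Mon(f)$, and every residual of $p_Z$ of order at most $k$ has the form $R'\setminus K_Z$
for a test $R'$.

Let $N(Z)\leq r$ be the number of nonempty monomials of $p_Z$. If $N(Z)=0$, then $f_x$ is
constant on $Z$. We say that a set \emph{fits} $Z$ if it is contained in some member of $Z$.

\begin{lemma}\label{lemfit}
If $\emptyset\neq Z'\subseteq Z$, then at least $N(Z')$ nonempty monomials of $p_Z$ fit $Z'$.
\end{lemma}

\begin{proof}
We have $K_Z\subseteq K_{Z'}$ and $p_{Z'}(w)=p_Z((K_{Z'}\setminus K_Z)\cup w)$. So for each
nonempty monomial $T'$ of $p_{Z'}$ there is a monomial $T$ of $p_Z$ with
$T\setminus K_{Z'}=T'$. These sets $T$ are nonempty and distinct. Each lies in the
corresponding $T'\cup K_{Z'}$, which fits $Z'$ because $T'\in\Delta_{Z'}$.
\end{proof}

\begin{lemma}\label{lemprogress}
Every node $Z$ with $N(Z)>0$ has a descendant $Z'$, at most $t$ levels below it, with
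$N(Z')\leq(1-\frac{1}{4t})N(Z)$.
\end{lemma}

\begin{proof}
Suppose not. Choose $T_1,\ldots,T_t$ independently and uniformly from the nonempty monomials of
$p_Z$. We claim that if $Z_0$ is $Z$ or a child of $Z$, then
\begin{equation}\label{eqfit}
\Pr[T_1\cup\cdots\cup T_t\mbox{ fits }Z_0]\geq 3/4.
\end{equation}
To see this we walk down the tree from $Z_0$. Suppose we have reached a node $Z_{j-1}$, at most
$j$ levels below $Z$, all of whose members contain $T_1,\ldots,T_{j-1}$. By our assumption and
Lemma~\ref{lemfit}, $T_j$ fits $Z_{j-1}$ with probability more than $1-\frac{1}{4t}$. If it
does, write $T_j=S\setminus K_Z$ with $S\in\Mon(f)$. All members of $Z_{j-1}$ contain $K_Z$, so
the test $S$ has a nonempty yes-part in $Z_{j-1}$. Let $Z_j$ be the corresponding child.
All $t$ steps succeed with probability at least $3/4$, and then any member of $Z_t$
witnesses the event in~(\ref{eqfit}).

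Assign to each nonempty monomial of $p_Z$ a block contained in it, and let $B_j$ be the block
assigned to $T_j$. The $B_j$ are independent and identically distributed. We show that both
conclusions of Lemma~\ref{lemcore} fail for $p_Z$, which is a contradiction.

Taking $Z_0=Z$ in~(\ref{eqfit}) gives $\Pr[B_1\cup\cdots\cup B_k\in\Delta_Z]\geq 3/4$, so (b) fails.

Next, let $R=R'\setminus K_Z$ be a nonempty residual of order at most $k$, with $R'$ a test.
By the definition of $K_Z$, some member of $Z$ does not contain $R$. So the no-part of $R'$ in
$Z$ is nonempty. Let $Z_0$ be the corresponding child. No member of $Z_0$ contains $R$, and
hence no set that fits $Z_0$ contains $R$. By~(\ref{eqfit}),
$\Pr[R\subseteq B_1\cup\cdots\cup B_t]\leq 1/4$, so (a) fails.
\end{proof}

\begin{proof}{\bf of Theorem~\ref{thsparse}. }
For each $x\in X_0$, start at the root and apply Lemma~\ref{lemprogress} until $N(Z)=0$. Since
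$r(1-\frac{1}{4t})^{4td}\leq re^{-d}<1$, at most $4td$ applications are needed. So $f_x$ is
constant on some node of depth at most $H=4t^2d\in O(d^{13})$.

By~(\ref{eqtree}) there are at most $2(2L)^H$ such nodes. Hence at least $|X_0|/(4(2L)^H)$ rows
take the same constant value on the same node, and this node has at least $|Y_0|/(2(8L)^H)$
elements. Because $\log L\in O(d^3)$, we have found a monochromatic rectangle of density
$2^{-O(d^{16})}$ in $X_0\times Y_0$. The submatrix was arbitrary and $\rank(f)\leq r$, so
Lemma~\ref{lemnw} gives $D(f)\in O(d^{17})$.
\end{proof}

\subsection{Consequences}

Let $Q(f)$ be the exact qubit complexity without entanglement. From Theorem~\ref{thmain}
and~(\ref{eqbw}) we obtain:

\begin{corollary}
If $f$ is hereditary and nonconstant, then $Q^*(f)\leq Q(f)\leq D(f)\in O(Q^*(f)^{17})$.
\end{corollary}

The theorem also says something about arbitrary functions.

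\begin{corollary}\label{corhrank}
Every nonconstant Boolean $f$ satisfies $\log\hrank(f)\leq D(f)\in O(\log^{17}(\hrank(f)+1))$.
\end{corollary}

\begin{proof}
The upper bound holds because a protocol for a matrix also solves its submatrices.
For the lower bound, take an optimal protocol. Its accepting leaves are $n\leq 2^{D(f)}$
disjoint rectangles. Map each row, and each column, to the set of these rectangles that it
meets. Let $X'$ and $Y'$ be the down-closures of the two resulting families. Then
$|x\cap y|\leq 1$ on $X'\times Y'$. The function $|x\cap y|$ on this domain is hereditary,
contains $f$, and has rank at most $n$.
\end{proof}

\section{Bounded-Error Protocols}

\subsection{Large rank forces disjointness}

Formally, $\ud(f)$ is the largest $m$ for which there are a bit $c$, rows $x_A$ and columns
$y_B$, indexed by $A,B\subseteq[m]$, such that
$$
f(x_A,y_B)=c\ \mbox{ if }A\cap B=\emptyset,\qquad f(x_A,y_B)=1-c\ \mbox{ if }|A\cap B|=1.
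$$
It is well known that an input with many sensitive 0s yields such a submatrix. An input with
many sensitive 1s need not, as the AND of all variables shows. The point of the proof below is
that large rank supplies sensitive 1s in so many different places that Bob cannot tell which
ones matter.

To make this precise we use a lemma of Alon, Hanneke, Holzman and Moran~\cite{ahhm} on partial
concept classes, whose proof is recalled in Appendix~\ref{appahhm}. Consider a family of pairs
$(J,S)$ with $J\subseteq S\subseteq V$. It \emph{shatters} $I\subseteq V$ if for every
$A\subseteq I$ it contains a pair with $A\subseteq J$ and $(I\setminus A)\cap S=\emptyset$.

\begin{lemma}[Alon, Hanneke, Holzman, Moran]\label{lemahhm}
Let $|V|=v$, and suppose a family of pairs shatters no set of more than $u$ elements. Then there
is a collection of at most $(v+1)^{u\log(v+1)}$ sets such that every pair $(J,S)$ of the family
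has $J\subseteq C\subseteq S$ for some $C$ in the collection.
\end{lemma}

\begin{proof}{\bf of Theorem~\ref{thud}. }
We begin as in~\cite{bbcdl}, by finding a set of variables on all of whose subsets some
restriction has full degree. Let $V\subseteq[n]$ be a largest set such that every subset of $V$
is the intersection of $V$ with a member of $\Mon(f)$, and let $v=|V|$. The Sauer--Shelah lemma
gives $\rank(f)=|\Mon(f)|\leq(n+1)^v$. So it suffices to prove $v\in O(u^2\log^4u)$.

Let $S\subseteq V$ with $|S|\geq v/2$. Choose a row $x$ that has a monomial $S\cup w$ with
$w\cap V=\emptyset$, and take $w$ minimal for this row. In the function $z\mapsto f_x(z\cup w)$
on subsets of $S$, the coefficient of $S$ is
$\sum_{w'\subseteq w}a_{S\cup w'}(x)=a_{S\cup w}(x)\neq 0$. By Huang's
inequality~(\ref{eqsens}) there is a $z\subseteq S$ such that $f_x$ is sensitive at $z\cup w$ to
at least $\sqrt{v/2}$ coordinates of $S$.

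At most $u$ of these coordinates lie outside $z$. Indeed, for sets $A,B$ of such coordinates, the
row $y\mapsto f_x(y\cap(z\cup w\cup A))$ has the value $f_x(z\cup w\cup(A\cap B))$ in column
$z\cup w\cup B$, and this is an instance of unique disjointness. So the set $J_S$ of sensitive
coordinates inside $z$ has size at least $\tau=\sqrt{v/2}-u$.
Let $h_S(y)=f_x(y\cap(z\cup w))$. This is a row of $f$ with two properties:
\begin{enumerate}
\item $h_S$ does not depend on the variables in $V\setminus S$;
\item $h_S([n]\setminus\{i\})\neq h_S([n])$ for all $i\in J_S$.
\end{enumerate}
For some bit $c$, at least $2^{v-2}$ of the sets $S$ have $h_S([n])=c$. Consider the family of
their pairs $(J_S,S)$, and suppose it shatters $I$. For $A\subseteq I$, let $x_A$ be the row $h_S$
of a pair with $A\subseteq J_S$ and $(I\setminus A)\cap S=\emptyset$. For $B\subseteq I$, let
$y_B=[n]\setminus B$. By property~1, $f(x_A,y_B)=h_S([n]\setminus(A\cap B))$. This is $c$ if
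$A\cap B=\emptyset$, and by property~2 it is $1-c$ if $|A\cap B|=1$. Hence $|I|\leq u$.

Now apply Lemma~\ref{lemahhm}. Each of our sets $S$ contains a set $C$ of the collection with
$|C|\geq\tau$, and each such $C$ lies in at most $2^{v-\tau}$ subsets of $V$. Therefore
$2^{v-2}\leq(v+1)^{u\log(v+1)}2^{v-\tau}$, that is,
$$
\sqrt{v/2}\leq u+u\log^2(v+1)+2.
$$
This implies $v\in O(u^2\log^4u)$.
\end{proof}

The exponent 2 cannot be lowered. Let $g$ be an AND of $\sqrt n$ ORs of $\sqrt n$ variables each.
Then $g(x\wedge y)$ has rank $(2^{\sqrt n}-1)^{\sqrt n}=2^{\Omega(n)}$. Its 0s and its 1s can both
be covered by $2^{O(\sqrt n\log n)}$ monochromatic rectangles, whereas unique disjointness on $m$
elements needs at least $(3/2)^m$~\cite{kw}. So $\ud(f)\in O(\sqrt n\log n)$.

The standard lower bounds for disjointness only need correctness on pairs with
$|A\cap B|\leq 1$. They are $\Omega(m)$ for randomized protocols~\cite{ks,razborov92},
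$\Omega(\sqrt m)$ for quantum protocols with entanglement~\cite{razborov03}, and $\Omega(\sqrt m)$
for Merlin--Arthur protocols that certify disjointness~\cite{klauck}. Writing $\mathit{MA}$ for
Merlin--Arthur complexity, Theorems~\ref{thmain} and~\ref{thud} give:

\begin{corollary}\label{cordich}
Let $f$ be hereditary with $Y=\bits^n$. Up to powers of $\log n$, the following are polynomially
related: $\ud(f)$, $\log\rank(f)$, $D(f)$, $R_2^{pub}(f)$, $Q_2^*(f)$, and
$\max(\mathit{MA}(f),\mathit{MA}(\overline{f}))$.
\end{corollary}

For AND-functions the exponents are small. It is proved in~\cite{klmy} that
$D(f)\in O(b^2\log\rank(f)\cdot\log n)$, where $b$ is the largest number of disjoint sensitive
sets of 0s at one input of $g$. Such sets give an instance of unique disjointness, so
$b\leq\ud(f)$. Hence:

\begin{corollary}
Let $f(x,y)=g(x\wedge y)$ with $n\geq 2$, and let $u=\max(\ud(f),2)$. Then
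$D(f)\in O(u^4\log^4u\cdot\log^2n)$. The same bound holds with $\max(R_2^{pub}(f),2)$ in place
of $u$.
\end{corollary}

\subsection{Approximate rank and approximating polynomials}

The players have one advantage over a polynomial. Every 0 of $x\wedge y$ is seen by at least one
of them, so one of them sees at least half of the 0s. If the 0s spell a codeword, that player can
decode it for free.

\medskip

\begin{proof}{\bf of Theorem~\ref{thmon}. }
Choose greedily a code $\mathcal{C}\subseteq[N]^k$ in which distinct words agree in fewer than
$k/2$ positions. Each word chosen rules out at most $2^kN^{k/2}$ words, so we can take
$|\mathcal{C}|\geq(N/4)^{k/2}$. Index the variables by $[k]\times[N]$, viewed as $k$ groups. For
$c\in\mathcal{C}$ let $O_c=\{(j,c_j)\mid j\in[k]\}$, and let $z_c$ be the string whose set of 0s
is $O_c$. For $\mathcal{E}\subseteq\mathcal{C}$, let $g_{\mathcal{E}}$ be the indicator function
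of $\{z_c\mid c\in\mathcal{E}\}$.

\medskip
{\bf Every $\mathcal{E}$ has a cheap protocol.}
Let $A$ and $B$ be the sets of 0s of $x$ and $y$. The players must decide whether $A\cup B=O_c$ for
some $c\in\mathcal{E}$. They run the following check twice, the second time with their roles
exchanged, and accept if either run accepts.

Alice rejects unless $|A|\geq k/2$ and $A\subseteq O_c$ for some $c\in\mathcal{E}$. There is at most
one such $c$. Bob rejects if he has two 0s in one group. It remains to check in every group $j$ that
Bob either has his 0 at position $c_j$, or has no 0 while $(j,c_j)\in A$.

A random choice shows that there is a family of $O(\log N)$ maps $\phi:[N]\to[16]$ such that any two
distinct positions collide under at most a tenth of the maps. Alice picks a random member and
announces it with $O(\log\log N)$ bits. In each group Bob holds one of 17 symbols: the hash of the
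position of his 0, or a blank if he has none. In group $j$ Alice forbids all symbols except
$\phi(c_j)$ and, if $(j,c_j)\in A$, the blank. If $A\cup B=O_c$, then Bob holds no forbidden symbol.
Otherwise he holds one with probability at least $9/10$. Deciding which is the case is a disjointness
problem on $17k$ elements. The protocol of Aaronson and Ambainis~\cite{aa} solves it with
$O(\sqrt k)$ qubits and error $1/20$. The total error of both runs is at most $3/10$.

\medskip
{\bf Some $\mathcal{E}$ needs many monomials.}
Suppose every $g_{\mathcal{E}}$ is approximated by a polynomial $p$ with at most $m$ monomials.
Then $\mathcal{E}$ is determined by the signs of the nonzero numbers $p(z_c)-1/2$. There are at most
$2^{nm}$ ways to choose $m$ monomials. For each choice, the equations $p(z_c)=1/2$ cut the
$m$-dimensional space of coefficients into at most $(|\mathcal{C}|+1)^m\leq 2^{nm}$ open cells, and
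the signs are constant on each cell. So $2^{|\mathcal{C}|}\leq 2^{2nm}$, which gives
$m\geq|\mathcal{C}|/(2n)$.
\end{proof}

With $N=16$ we get $\widetilde{\rank}(f)\leq 2^{O(\sqrt n)}$ and
$\widetilde{\mon}(g)\geq 2^{\Omega(n)}$. With $k=4$ we get
$\widetilde{\rank}(f)\leq(\log n)^{O(1)}$ and $\widetilde{\mon}(g)\in\Omega(n)$.
The results of~\cite{bbcdl} imply
$\log\widetilde{\mon}(g)\in O(\log^3\widetilde{\rank}(f)\cdot\log n)$. The first example shows that
the exponent here cannot go below 2, and the second that the dependence on $n$ cannot be removed.

\section{Open Problems}

We close with three questions.

First, is $\log\hrank(f)$ bounded by a polynomial in $\log\rank(f)$? By Corollary~\ref{corhrank} this
is the log-rank conjecture, restated as a problem about extending matrices. Our proof uses
down-closedness only to know that Alice's polynomial is still Boolean on certain small unions of
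blocks above $K_Z$. For functions $g(x\oplus y)$ we know no substitute for this.

Second, how small can the exponent in Theorem~\ref{thmain} be made? It is at least 2, because of clique
versus independent set~\cite{gpw,pabbaraju}. We expect that 17 is far from the truth.

Third, does every AND-function satisfy $Q_2^*(f)\in\Omega(\sqrt{\log\rank(f)/\log n})$? This would be
the optimal bounded-error version of~(\ref{eqbw}). It is known with a cube root in place of the square
root~\cite{bbcdl}. Theorem~\ref{thud} gives the square root, up to logarithmic factors, for randomized
protocols.

\appendix

\section{Proof of Lemma~\ref{lemnw}}\label{appnw}

Delete repeated rows and columns. A Boolean matrix of rank at most $r$ then has at most $2^r$ of each.
The players maintain a submatrix containing their inputs. If its rank is at most 1, its 1s form a
rectangle and they finish with two bits.

If its rank is $\rho\geq 2$, take a monochromatic rectangle $A\times B$ of density at least $2^{-c}$.
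By the Frobenius rank inequality, the rank of the rows in $A$ plus the rank of the columns in $B$ is at
most $\rho+1$. If the rows have the smaller rank, Alice says whether $x\in A$. Otherwise Bob says
whether $y\in B$. A ``yes'' at least halves $\rho-1$, and a ``no'' removes at least a $2^{-c}$ fraction
of the entries.

A run therefore contains at most $\log r+1$ answers ``yes'' and at most $2r2^c$ answers ``no''. It is
determined by the positions of the former and by the two final bits. So the protocol has
$2^{O((c+\log r)\log r)}$ leaves. A protocol with $\Lambda$ leaves can be rebalanced to depth
$O(\log\Lambda)$~\cite[Chapter~2]{kn}, which proves the lemma. \hfill$\Box$

\section{Proof of Lemma~\ref{lemahhm}}\label{appahhm}

Let $V=[v]$. A pair $(J,S)$ gives label 1 to the elements of $J$, label 0 to those outside $S$, and no
label to the others. For a subfamily $\mathcal{K}$, let $\sigma_i(\mathcal{K})$ be the number of subsets
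of $\{i,\ldots,v\}$ that it shatters, and let $\mathcal{K}_{i,b}$ consist of its pairs that give $i$ the
label $b$. Then
$$
\sigma_i(\mathcal{K})\geq\sigma_{i+1}(\mathcal{K}_{i,0})+\sigma_{i+1}(\mathcal{K}_{i,1}).
$$
Indeed, $\mathcal{K}$ shatters every set $I\subseteq\{i+1,\ldots,v\}$ that one of the two parts shatters,
and it also shatters $I\cup\{i\}$ if both parts shatter $I$.

Given a pair of the family, start with $\mathcal{K}$ equal to the whole family and scan $i=1,\ldots,v$.
Predict the bit $b$ for which $\sigma_{i+1}(\mathcal{K}_{i,b})$ is larger, taking $b=0$ in case of a tie.
If the pair gives $i$ the label $1-b$, record a mistake, output $1-b$, and replace $\mathcal{K}$ by
$\mathcal{K}_{i,1-b}$. Otherwise output $b$ and keep $\mathcal{K}$. The set $C$ of positions with
output 1 satisfies $J\subseteq C\subseteq S$.

The number $\sigma_i(\mathcal{K})$ starts at no more than $(v+1)^u$, never increases, and is at least
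halved by each mistake. It ends at 1, since $\mathcal{K}$ still contains the given pair. So there are at
most $u\log(v+1)$ mistakes. Their positions determine $C$, which leaves at most $(v+1)^{u\log(v+1)}$
possibilities. \hfill$\Box$

\end{document}
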